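\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\Tm}{T_{\rm max}}
\allowdisplaybreaks

\title{The optimal logistic damping in the fully parabolic chemotaxis system is of order $\sqrt n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to absolute constants, how strong the logistic source $au-\mu u^2$ must be to prevent blow-up in the fully parabolic Keller--Segel system in large dimension $n$. Let $\chi$ be the sensitivity and $\alpha$ the signal production rate. In a smooth bounded convex domain, all solutions are global and bounded if $\mu\ge7\sqrt n\,|\chi|\alpha$, for every relaxation time $\tau>0$. The known explicit condition $\mu>n\chi\alpha/4$ is linear in $n$. Conversely, there is an absolute constant $c_0>0$ such that, if $\tau=1$ and $\chi\alpha<\mu\le c_0\sqrt n\,\chi\alpha$, then finite-time blow-up occurs in every smooth bounded domain. Thus, unlike in the parabolic-elliptic system, no damping coefficient prevents blow-up in all dimensions. Both results hold under homogeneous Neumann conditions and under the nonlinear condition $\frac{\partial u}{\partial\nu}=|u|^p$ with $1<p<\frac32$.
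\end{abstract}

\section{Introduction}
This paper deals with the chemotaxis system
\begin{equation}\label{KS}\tag{KS}
\begin{cases}
u_t=\Delta u-\chi\nabla\cdot(u\nabla v)+au-\mu u^2,& x\in\Omega,\ t\in(0,\Tm),\\
\tau v_t=\Delta v+\alpha u-\beta v,& x\in\Omega,\ t\in(0,\Tm),
\end{cases}
\end{equation}
in a smooth bounded domain $\Omega\subset\R^n$, $n\ge2$, where $a,\alpha,\beta,\mu,\tau>0$ and $\chi\ne0$. The boundary conditions are
\begin{equation}\label{bc}
\frac{\partial u}{\partial\nu}=\kappa|u|^p,\qquad\frac{\partial v}{\partial\nu}=0\qquad\text{on }\partial\Omega,\qquad\text{with }\kappa\ge0,\quad1<p<\tfrac32.
\end{equation}
The choice $\kappa=0$ gives the usual no-flux problem, and $\kappa=1$ gives the problem introduced by Le \cite{Le1}. The initial data
\begin{equation}\label{ic}
u(\cdot,0)=u_0,\qquad v(\cdot,0)=v_0
\end{equation}
are nonnegative, belong to $C^{2+\vartheta}(\bar\Omega)$ with $\vartheta=p-1$, and satisfy \eqref{bc}. In this model, which goes back to \cite{KS}, cells of density $u$ move along the gradient of a signal $v$ which they produce. The drift favors aggregation when $\chi>0$, and the term $-\mu u^2$ opposes it. The two effects have the same scaling, so the outcome depends on the ratio $\mu/(\chi\alpha)$.

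Let us recall what is known for $\chi>0$ and $\kappa=0$. In the parabolic-elliptic case $\tau=0$, Tello and Winkler \cite{TW} proved boundedness for $\mu>\frac{n-2}n\chi\alpha$. For closely related parabolic-elliptic systems, Fuest \cite{Fuest} found blow-up when $\mu<\frac{n-4}n\chi\alpha$, and Liu, Wang and Zhou \cite{LWZ} reached the Tello--Winkler value in $\R^3$. In particular, when $\tau=0$ the single condition $\mu\ge\chi\alpha$ prevents blow-up in every dimension.

In the fully parabolic case every $\mu>0$ suffices when $n=2$ \cite{OTYM}. For $n\ge3$ and convex $\Omega$, Winkler \cite{W10} proved boundedness for large $\mu$, and for
\begin{equation}\label{linear}
\mu>\frac n4\chi\alpha
\end{equation}
when $\tau=1$. Jiang \cite{Jiang} recently extended \eqref{linear} to all $\tau>0$. Xiang \cite{Xiang} asked how strong the damping really has to be and gave further explicit conditions, and a condition involving a maximal regularity constant appears in \cite{ZLBZ}. In the opposite direction, large transient densities were found in \cite{W17}. These results leave open whether the required damping grows with $n$ at all.

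For $\kappa=1$, Le \cite{Le1} recovered the Tello--Winkler condition when $\tau=0$. For $\tau=1$ he proved boundedness when $n=2$, and when $n=3$, $p<\frac75$ and $\mu$ exceeds some $\mu_0$. The last result was extended to all $n$ and all $p<\frac32$ in \cite{Le2}. The optimal $\mu_0$ is left open in \cite[Remark 4.2]{Le1}. Both boundary conditions thus lead to the same problem.

\medskip
\textbf{Main Question:} \textit{How large must $\mu$ be in order to prevent blow-up in the fully parabolic system?}
\medskip

We show that the answer is neither of order $1$ nor of order $n$. Heuristically, the heat kernel at time $s$ lives on a shell of radius $\sqrt{2ns}$ and width $\sqrt s$. If cells gather on such a shrinking shell, then $-\Delta v$ can be about $\sqrt n$ times larger than $\alpha u$ there. Our first theorem says that damping of this order is enough.

\begin{theorem}\label{thm-bdd}
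Let $\Omega\subset\R^n$, $n\ge2$, be a bounded convex domain with smooth boundary, and let $\tau>0$. If
\[
\mu\ge7\sqrt n\,|\chi|\alpha,
\]
then \eqref{KS}, \eqref{bc}, \eqref{ic} has a unique global nonnegative classical solution, and this solution is bounded in $\Omega\times(0,\infty)$.
\end{theorem}

The second theorem says that damping of this order is necessary.

\begin{theorem}\label{thm-blow}
There is an absolute constant $c_0>0$ with the following property. Let $\Omega\subset\R^n$ be a bounded domain with smooth boundary, $x_0\in\Omega$, $\tau=1$, $\chi>0$, and
\[
\chi\alpha<\mu\le c_0\sqrt n\,\chi\alpha.
\]
Then there are smooth nonnegative initial data for which the solution of \eqref{KS}, \eqref{bc}, \eqref{ic} blows up at a finite time $T$. Moreover,
\[
\lim_{t\nearrow T}\ \sup_{x\in\Omega}\Big|\chi\alpha(T-t)u(x,t)-U\Big(\frac{x-x_0}{\sqrt{T-t}}\Big)\Big|=0,
\]
where $U$ is a smooth positive radial function on $\R^n$ which vanishes at infinity.
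\end{theorem}

Let $\mu_*$ be the infimum of all $\mu_0>0$ such that, for every $\mu>\mu_0$, all solutions are global and bounded. The two theorems give at once:

\begin{corollary}
If $\tau=1$, $\chi>0$, $n>c_0^{-2}$ and $\Omega$ is convex, then
\[
c_0\sqrt n\,\chi\alpha\le\mu_*\le7\sqrt n\,\chi\alpha.
\]
\end{corollary}

\begin{remark}
Every fixed $\mu>\chi\alpha$, however large, allows blow-up in all sufficiently high dimensions. For the same parameters and $\tau=0$, all solutions in convex domains are bounded \cite{TW,Le1}. The singularity is therefore caused by the time derivative in the signal equation.
\end{remark}

\begin{remark}
These are results about large $n$. Theorem \ref{thm-bdd} improves on \eqref{linear} for $n>784$. The constant $c_0$ comes from a compactness argument and is not explicit. We do not determine $\mu_*$ for $n=3$, and we do not treat blow-up for $\tau\ne1$.
\end{remark}

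Section \ref{s-local} recalls the local theory, and Section \ref{s-prel} collects the tools. Section \ref{s-apriori} proves a subcritical bound for heat kernel averages of $u$, in which the dimension enters through the Li--Yau inequality. Section \ref{s-global} turns this bound into $L^q$ bounds. In Section \ref{s-self} we construct a backward self-similar solution and study the linearization around it. The main theorems are proved in Section \ref{s-main}.

\section{Local well-posedness}\label{s-local}
The following is standard; see \cite{Amann93}, \cite[Theorem 2.2]{Le1} and \cite[Lemma 2.1]{Le2}.

\begin{lemma}\label{local}
There are $\Tm\in(0,\infty]$ and a unique nonnegative solution $u,v\in C^{2,1}(\bar\Omega\times[0,\Tm))$ of \eqref{KS}, \eqref{bc}, \eqref{ic}. If $\Tm<\infty$, then $\|u(t)\|_{L^\infty}+\|v(t)\|_{W^{1,\infty}}$ is unbounded on $(0,\Tm)$.
\end{lemma}

Pass to the variables $\sqrt\beta x$, $\beta t$, $|\chi|\alpha u/\beta$ and $|\chi|v$. This replaces $\mu$ by $\mu/(|\chi|\alpha)$, rescales $\Omega$, $a$ and $\kappa$, and keeps $\tau$ and $p$. From now on we therefore assume
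\[
\alpha=\beta=|\chi|=1.
\]

\section{Preliminaries}\label{s-prel}
Let $e^{\sigma\Delta}$ be the Neumann heat semigroup of $\Omega$, and let $G_\sigma(x,y)$ be its kernel.

\begin{lemma}\label{heat}
Let $\Omega$ be convex, $\sigma>0$ and $f\in C(\bar\Omega)$. Then
\begin{gather}
\frac{|\nabla_yG_\sigma|^2}{G_\sigma}\le\partial_\sigma G_\sigma+\frac n{2\sigma}G_\sigma,\label{LY}\\
2\sigma|\nabla e^{\sigma\Delta}f|^2\le e^{\sigma\Delta}(f^2)-(e^{\sigma\Delta}f)^2,\label{grad}\\
|\Delta e^{\sigma\Delta}f|^2\le\frac{n^2}{\sigma^2}B_\sigma(f^2),\label{lap}
\end{gather}
where $B_\sigma:=(1+\frac\sigma n\Delta)e^{\sigma\Delta}$ preserves positivity and satisfies $B_\sigma1=1$.
\end{lemma}

\begin{proof}
Estimate \eqref{LY} is the Li--Yau inequality for a convex boundary \cite[Theorem 1.1]{LY}. Estimate \eqref{grad} is the reverse local Poincar\'e inequality (see \cite{BGL}). Indeed, if $g=e^{\sigma\Delta}f$, then $g^2+2\sigma|\nabla g|^2$ is a subsolution of the heat equation, and its normal derivative is nonpositive by convexity. Finally, \eqref{LY} gives $|\partial_\sigma G_\sigma|\le\partial_\sigma G_\sigma+\frac n\sigma G_\sigma$. The right side is the kernel of $\frac n\sigma B_\sigma$, so \eqref{lap} follows from the Cauchy--Schwarz inequality.
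\end{proof}

A short average in $\sigma$ turns \eqref{LY} into a pointwise bound on the logarithmic gradient.

\begin{lemma}\label{kernel}
Let $\Omega$ be convex, $s>0$, $\omega=\frac n{2s}$ and $K=\omega\int_0^\infty e^{-\omega\sigma}G_{s+\sigma}\,d\sigma$. Then $\int_\Omega K(x,y)\,dy=1$ and
\[
|\nabla_yK|\le\sqrt{n/s}\,K,\qquad G_s\le2K,\qquad|\Delta_yK|\le\omega K.
\]
\end{lemma}

\begin{proof}
Integration by parts in $\sigma$ gives $\Delta_xK=\Delta_yK=\omega(K-G_s)$. By the Cauchy--Schwarz inequality and \eqref{LY},
\[
0\le\frac{|\nabla_yK|^2}K\le\omega\int_0^\infty e^{-\omega\sigma}(\partial_\sigma+\omega)G_{s+\sigma}\,d\sigma=\omega(2K-G_s).
\]
All three estimates follow.
\end{proof}

We take two facts from \cite[Lemma 3.6 and Theorem 5.1]{Le1}. The second is stated there for $\kappa=1$. The case $\kappa>0$ follows by rescaling $u$, and for $\kappa=0$ the boundary terms in its proof are absent.

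\begin{lemma}\label{Le}
(i) For $q\ge2$ and $\epsilon>0$ there is $C>0$ such that every nonnegative $g\in C^1(\bar\Omega)$ satisfies
\[
\int_{\partial\Omega}g^{p+q-1}\le\epsilon\int_\Omega g^{q+1}+\epsilon\int_\Omega|\nabla g^{q/2}|^2+C.
\]
(ii) If $\|u(t)\|_{L^q}$ is bounded on $(0,\Tm)$ for some $q>n$, then so is $\|u(t)\|_{L^\infty}+\|v(t)\|_{W^{1,\infty}}$.
\end{lemma}

The last tool is a form of Krasnoselskii's theorem on cones.

\begin{lemma}\label{index}
Let $X_+$ be a closed cone in a Banach space. Let $\Phi:X_+\to X_+$ be continuous and compact, with $\|\Phi(U)\|=o(\|U\|)$ as $U\to0$. Let $O\subset X_+$ be a bounded relatively open set containing $0$, and let $\zeta\in X_+\setminus\{0\}$. If $U\ne\Phi(U)+t\zeta$ for all $t\ge0$ and all $U$ in the relative boundary of $O$, then $\Phi$ has a nonzero fixed point.
\end{lemma}

\begin{proof}
We use the fixed point index in $X_+$ \cite[Sections 11--12]{Amann76}. For large $t$ the map $\Phi+t\zeta$ has no fixed point in $O$, so $\Phi$ has index $0$ on $O$. On a small ball around $0$ it has index $1$. Additivity of the index gives the claim.
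\end{proof}

\section{A priori estimates}\label{s-apriori}
In this section and the next, $\Omega$ is convex and $\mu\ge7\sqrt n$. We fix $\theta\in(0,\frac1{50}]$ so small that
\begin{equation}\label{theta}
p+\frac1{2-2\theta}<2.
\end{equation}
Our aim is the following bound, which would be scale invariant for $\theta=0$.

\begin{theorem}\label{morrey}
There is $N_0>0$ such that $\|e^{s\Delta}u(t)\|_{L^\infty}\le N_0s^{\theta-1}$ for all $s\in(0,1]$ and $t\in[0,\Tm)$.
\end{theorem}

Extend functions by zero to $t<0$, and set $(T_\sigma f)(t)=e^{-\sigma}e^{\sigma\Delta}f(t-\tau\sigma)$. Duhamel's formula reads
\begin{equation}\label{duh}
v=v^0+\int_0^\infty T_\sigma u\,d\sigma,\qquad v^0(t)=e^{-t/\tau}e^{(t/\tau)\Delta}v_0,
\end{equation}
and $\nabla v^0$ and $\Delta v^0$ are bounded. Fix $t_0<\Tm$ and define the finite number
\[
N=\max\Big\{N_0,\ \sup_{0<s\le1,\ 0\le t\le t_0}s^{1-\theta}\|e^{s\Delta}u(t)\|_{L^\infty}\Big\}.
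\]
Here $N_0\ge3$ will be chosen large, independently of $t_0$. We must show that $N=N_0$. For $t\le t_0$ and all $\sigma>0$,
\begin{equation}\label{Tu}
0\le T_\sigma u\le N\sigma^{\theta-1},\qquad|\nabla T_\sigma u|\le2^{-\theta}N\sigma^{\theta-\frac32}.
\end{equation}
The first bound uses $e^{-\sigma}\le\sigma^{\theta-1}$ for $\sigma\ge1$. For the second, write $T_\sigma=T_{\sigma/2}T_{\sigma/2}$ and note that the right side of \eqref{grad} is at most $\frac14\|f\|_{L^\infty}^2$ when $f\ge0$.

Now fix $s\in(0,1]$. Let $K$ denote both the kernel of Lemma \ref{kernel} and the associated integral operator. Put
\[
D=Ns^{\theta-1},\qquad\Lambda=\tfrac32\sqrt n\,D,\qquad(\A f)(t)=\Lambda\int_0^te^{-\Lambda(t-t')}e^{(t-t')\Delta}Kf(t')\,dt',
\]
\[
\|f\|_\A=\sup_{\bar\Omega\times[0,t_0]}\big(\A|f|^2\big)^{1/2},\qquad Q=\|u\|_\A.
\]
The operator $\A$ preserves positivity and $\A1\le1$. The quantity $\|\cdot\|_\A$ is a supremum of weighted $L^2$ seminorms, so it obeys Minkowski's inequality. Note also that
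\begin{equation}\label{sD}
D\ge N_0,\qquad s^{-1}\le D^{1/(1-\theta)}\le D^2.
\end{equation}
In the rest of this section, $C$ is independent of $s$, $t_0$, $N_0$ and $N$.

\begin{lemma}\label{vest}
If $N_0$ is large enough, then
\[
\|\nabla v\|_\A\le\sqrt s\,\big(\tfrac32D+2Q\big),\qquad\|\Delta v\|_\A\le C(1+Q\ln D).
\]
\end{lemma}

\begin{proof}
The operator $\A$ commutes with time delays, with $e^{\sigma\Delta}$ and with $B_\sigma$. Hence Lemma \ref{heat} gives
\begin{equation}\label{TA}
\|T_\sigma u\|_\A\le e^{-\sigma}Q,\qquad\|\nabla T_\sigma u\|_\A\le\frac Q{\sqrt{2\sigma}},\qquad\|\Delta T_\sigma u\|_\A\le\frac{ne^{-\sigma}}\sigma Q.
\end{equation}
In \eqref{duh} we use \eqref{TA} for $\sigma<2s$ and \eqref{Tu} for $\sigma>2s$. This yields
\[
\|\nabla v\|_\A\le C+2\sqrt s\,Q+\frac{\sqrt2}{1-2\theta}\sqrt s\,D.
\]
Since $\frac{\sqrt2}{1-2\theta}<1.48$ and $\sqrt sD\ge N_0$, the first estimate follows.

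For the second, let $g=\int_0^\infty e^{-D^2\sigma}T_\sigma u\,d\sigma$. By \eqref{TA},
\[
\|\Delta(v-g)\|_\A\le C+nQ\int_0^\infty\min\{1,D^2\sigma\}\frac{e^{-\sigma}}\sigma\,d\sigma\le C(1+Q\ln D),
\]
and also $\|g\|_\A\le Q/(1+D^2)$ and $\|\nabla g\|_\A\le2Q/D$. The function $g$ has zero initial and Neumann data, and it solves
\[
\tau g_t-\Delta g=f:=u-(1+D^2)g,\qquad\text{where }\|f\|_\A\le2Q.
\]
At a fixed point $(x,t)$, the operator $\A$ is integration over $\Omega\times(0,t)$ against a positive weight $w$. By Lemma \ref{kernel}, $|\nabla w|\le\sqrt{n/s}\,w$ and $|w_t|\le(\Lambda+\omega)w$. Squaring the equation and integrating by parts, we get
\begin{align*}
\iint wf^2&=\iint w\big(\tau^2g_t^2+|\Delta g|^2\big)+\tau\iint w\,\partial_t|\nabla g|^2+2\tau\iint g_t\nabla w\cdot\nabla g\\
&\ge\iint w|\Delta g|^2-\Big(\tau\Lambda+\tau\omega+\frac ns\Big)\iint w|\nabla g|^2.
\end{align*}
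The bracket is at most $CD^2$ by \eqref{sD}. Hence $\|\Delta g\|_\A\le CQ$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{morrey}]
To control the boundary term, we replace $u$ by a slightly convex function of $u$. Let $\delta=\frac32-p$ and $H(u)=u+1-(1+u)^{1-\delta}$. Then
\begin{gather*}
0\le H\le u,\qquad0\le uH'-H\le u-H\le u^{1-\delta},\\
0\le1-H'\le(1+u)^{-\delta},\qquad H''=\delta(1-\delta)(1+u)^{-1-\delta},
\end{gather*}
and
\[
(\partial_t-\Delta)H=-H''|\nabla u|^2-\chi\nabla\cdot(H\nabla v)-\chi(uH'-H)\Delta v+H'(au-\mu u^2).
\]
The function $KH$ satisfies the homogeneous Neumann condition. By Green's formula,
\[
(\partial_t-\Delta)KH=K(\partial_t-\Delta)H+\kappa\int_{\partial\Omega}K(\cdot,y)H'(u)u^p\,dS_y.
\]
We apply the trace embedding $W^{1,1}(\Omega)\to L^1(\partial\Omega)$, Lemma \ref{kernel} and Young's inequality. Since $2p-1+\delta=2-\delta$, the boundary term is at most
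\[
CK\big[u^{p-1}|\nabla u|+s^{-\frac12}u^p\big]\le K\big[H''|\nabla u|^2+C(1+u)^{2-\delta}+Cs^{-\frac12}u^p\big].
\]
Integrating the divergence term by parts and using Lemma \ref{kernel} again, we obtain
\[
(\partial_t-\Delta)KH\le K\Big[\sqrt{n/s}\,u|\nabla v|-\mu u^2+u^{1-\delta}|\Delta v|+C(1+u)^{2-\delta}+Cs^{-\frac12}u^p\Big].
\]
Add $\Lambda KH\le\Lambda Ku$ and apply Duhamel's formula. With the function $q=(\A u^2)^{1/2}$, H\"older's inequality gives
\begin{equation}\label{main}
\Lambda KH+\mu q^2\le\big(\Lambda+\sqrt{n/s}\,\|\nabla v\|_\A\big)q+E\qquad\text{on }\bar\Omega\times[0,t_0],
\end{equation}
where
\[
E=\Lambda\|u_0\|_{L^\infty}+Q^{1-\delta}\|\Delta v\|_\A+C(1+Q)^{2-\delta}+Cs^{-\frac12}Q^p.
\]
By Lemma \ref{vest}, \eqref{sD} and \eqref{theta}, we have $E\le C(D+Q)^{2-\delta'}$ for some $\delta'>0$ depending only on $p$ and $\theta$. So $E\le10^{-3}(D^2+Q^2)$ if $N_0$ is large. We now insert Lemma \ref{vest} and $\mu\ge7\sqrt n$ into \eqref{main} and divide by $\sqrt n$:
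\begin{equation}\label{main2}
\tfrac32D\,KH+7q^2\le(3D+2Q)q+10^{-3}(D^2+Q^2).
\end{equation}
Since $\sup q=Q$, this implies $5Q^2\le3DQ+10^{-3}(D^2+Q^2)$, and thus $Q\le\frac23D$. Using \eqref{main2} once more,
\[
\tfrac32D\,KH\le\tfrac1{28}\big(\tfrac{13}3D\big)^2+2\cdot10^{-3}D^2,\qquad\text{so that}\qquad KH\le0.45\,D.
\]
By Jensen's inequality, $Ku\le KH+(Ku)^{1-\delta}$. Hence $Ku\le0.46\,D$ if $N_0$ is large, and
\[
e^{s\Delta}u\le2Ku\le0.92\,Ns^{\theta-1}.
\]
This holds for all $s\in(0,1]$ and $t\le t_0$, which forces $N=N_0$. No requirement on $N_0$ involved $s$ or $t_0$, so the proof is complete.
\end{proof}

\section{Global boundedness}\label{s-global}
Theorem \ref{morrey} shows that $v$ is uniformly close to Lipschitz functions. We exploit this through interpolation and maximal regularity, as is done with a H\"older bound for $v$ in \cite[Section 5]{Jiang}.

\begin{lemma}\label{Lq}
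For every $q\ge2$, the norm $\|u(t)\|_{L^q}$ is bounded on $(0,\Tm)$.
\end{lemma}

\begin{proof}
Let $r=q+1$ and test the first equation with $u^{q-1}$. Lemma \ref{Le}(i) and Young's inequality give
\begin{equation}\label{Lq1}
\frac d{dt}\int_\Omega u^q+\frac1\tau\int_\Omega u^q+\frac{q\mu}2\int_\Omega u^r\le C\int_\Omega|\nabla v|^{2r}+C.
\end{equation}
For $s\in(0,1]$ put $h=\int_0^sT_\sigma u\,d\sigma$. By \eqref{Tu} with $N=N_0$, we have $|h|\le Cs^\theta$ and $|\nabla(v-h)|\le C(s)$. The Gagliardo--Nirenberg inequality $\|\nabla h\|_{L^{2r}}^2\le C\|h\|_{L^\infty}\|h\|_{W^{2,r}}$ then yields
\[
\int_\Omega|\nabla v|^{2r}\le Cs^{\theta r}\|h\|_{W^{2,r}}^r+C(s).
\]
Next, $\tau h_t-\Delta h+h=u-T_su$, with zero initial and Neumann data. Maximal $L^r$ regularity, applied to $e^{t/(\tau r)}h$, gives
\[
\int_0^te^{t'/\tau}\|h\|_{W^{2,r}}^r\,dt'\le C\int_0^te^{t'/\tau}\|u\|_{L^r}^r\,dt',
\]
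with $C$ independent of $s$ and $t$. Multiply \eqref{Lq1} by $e^{t/\tau}$ and integrate. If $s$ is fixed small enough, the term containing $h$ is absorbed by the left side, and the claim follows.
\end{proof}

\section{Self-similar solutions}\label{s-self}
In this section $\tau=\chi=1$, $\mu>1$ and $k=\frac n2>1$. We look for a solution of
\begin{equation}\label{scale}
\bar u_t=\Delta\bar u-\nabla\cdot(\bar u\nabla\bar v)-\mu\bar u^2,\qquad\bar v_t=\Delta\bar v+\bar u\qquad\text{in }\R^n\times(-\infty,0)
\end{equation}
of the form
\begin{equation}\label{ansatz}
\bar u=|t|^{-1}U(y),\qquad\bar v=V(y)-c\ln|t|,\qquad y=x/\sqrt{|t|}.
\end{equation}

\begin{theorem}\label{profile}
There is an absolute constant $c_0>0$ such that, if $1<\mu\le c_0\sqrt n$, then \eqref{scale} has a solution \eqref{ansatz} with smooth radial $U$ and $V$ satisfying $U>0$ and
\begin{equation}\label{decay}
U(y)+|\nabla V(y)|\le\frac C{1+|y|}.
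\end{equation}
\end{theorem}

We regard radial functions as functions of $z=|y|^2/4$. Put $P=-zV'$ and $\rho(z)=z^{k-1}e^{-z}/\Gamma(k)$. Since $\Delta=z\partial_z^2+k\partial_z$ and $\frac12y\cdot\nabla=z\partial_z$, the second equation of \eqref{scale} reads $\Delta V=c-P-U$, that is, $(\rho P)'=(U-c)\rho$. We solve it by setting
\begin{equation}\label{cP}
c=c[U]=\int_0^\infty U\rho,\qquad P=P[U]=\frac1\rho\int_0^z(U-c)\rho=\frac1\rho\int_z^\infty(c-U)\rho.
\end{equation}
The first equation then becomes
\begin{equation}\label{ode}
zU''+(k-z+P)U'+\big(P-c-1-(\mu-1)U\big)U=0.
\end{equation}

Let $X_+$ be the cone of nonnegative continuous functions on $[0,\infty)$ which vanish at infinity, with the supremum norm. The function
\[
R(z)=\frac1{\rho(z)}\int_z^\infty\rho=\int_0^\infty(1+\xi/z)^{k-1}e^{-\xi}\,d\xi
\]
is decreasing and greater than $1$. From $(z\rho)'=(k-z)\rho$ we get $R(z)\le\frac z{z-k}$ for $z>k$, and $\rho^{-1}\int_0^z\rho\le\frac z{k-z}$ for $z<k$. Hence every $U\in X_+$ satisfies
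\begin{gather}
P\le cR\quad\text{on }(0,\infty),\qquad|P|\le\frac z{k-z}\|U\|\quad\text{on }(0,k),\label{P1}\\
|P|\le C(k)\|U\|\min\{z,1\},\qquad(P-c)_+\le\frac{C(k)\|U\|}{1+z}.\label{P2}
\end{gather}

To apply Lemma \ref{index}, we show that $c[U]$ cannot take a certain small value. In the spirit of \cite{GS}, this is reduced to a Liouville theorem. Here the limit problem arises on the shell $|z-k|\lesssim\sqrt k$ as $n\to\infty$. Let
\[
g(x)=(2\pi)^{-\frac12}e^{-x^2/2},\qquad\gamma=\tfrac14g(128).
\]

\begin{lemma}\label{liouville}
There is no pair consisting of a number $\lambda\ge0$ and a positive function $Z\in C^2(\R)$, bounded on $(-\infty,0]$, such that $\int_\R\lambda Zg\le\gamma$ and
\[
Z''-xZ'+(W-1)Z=0,\qquad\text{where}\quad W(x)=\frac1{g(x)}\int_{-\infty}^x(\gamma-\lambda Z)g.
\]
\end{lemma}

\begin{proof}
Suppose that such a pair exists. Put $U=\lambda Z$, $Y=Z\sqrt g$ and $Jf=g^{-1}\int_x^\infty fg$. Then
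\begin{equation}\label{Y}
Y''=\Big(\frac{x^2}4+\frac12-W\Big)Y,\qquad W=\frac{\gamma-\int_\R Ug}g+JU-\gamma J1.
\end{equation}
Also $Jx=1$, and $J1\le1/x$ for $x>0$. If $\int Ug<\gamma$, then $W-x^2/4\to\infty$ as $x\to\infty$, and $Y$ changes sign by Sturm's theorem. Hence $\int Ug=\gamma$. In particular $\lambda>0$, and
\begin{equation}\label{WJ}
JU-1\le W\le JU\qquad\text{on }[1,\infty).
\end{equation}

We claim that $W\le64^2$ on $[1,\infty)$. The function $\ell=U'/U$ satisfies
\[
\ell'=x\ell-\ell^2+1-W\le x\ell-\ell^2+2\qquad\text{on }[1,\infty).
\]
If $x\ell<-2$ at some point, this inequality persists to the right. Then $\ell'\le-\ell^2$, and $\ell$ reaches $-\infty$ at a finite point, which is impossible. So $\ell\ge-2/x$, and $M=x^2U$ is nondecreasing on $[1,\infty)$. Integrating only over $[x,x+1/x]$, we find
\[
J(Mx^{-j})\ge2^{-j}e^{-3/2}Mx^{-j-1}\ge\tfrac1{36}Mx^{-j-1}\qquad(x\ge1,\ j=2,3).
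\]
By \eqref{WJ} and the case $j=2$,
\[
(\ell g)'\le(1-W)g\le\big(2-\tfrac1{36}Mx^{-3}\big)g.
\]
Integrate over $(x,\infty)$, using $\liminf_{x\to\infty}\ell g\ge0$ and the case $j=3$. This gives
\[
\frac{M'}M=\ell+\frac2x\ge\frac M{36^2x^4}.
\]
Thus $-(1/M)'\ge36^{-2}x^{-4}$, and another integration over $(x,\infty)$ gives $M\le3\cdot36^2x^3$. So $U\le64^2x$, and the claim follows from \eqref{WJ}.

Consequently $W\le x^2/4$ for $x\ge128$. The function $g^{-1}\int_{-\infty}^xg$ is increasing, so $W\le\gamma/g(128)=\frac14$ for $x\le128$. By \eqref{Y}, the positive function $Y$ is convex on $\R$. But $Z$ grows at most linearly, so $Y\to0$ at both ends. This is a contradiction.
\end{proof}

\begin{lemma}\label{barrier}
There is an absolute constant $c_0>0$ such that, if $1<\mu\le c_0\sqrt n$, then no $U\in X_+$ with $c[U]=\gamma/\sqrt k$ is a positive solution of \eqref{ode} on $(1,\infty)$.
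\end{lemma}

\begin{proof}
Otherwise there are such functions for parameters $k=k_j$ and $\mu=\mu_j>1$ with $\mu_j/\sqrt{k_j}\to0$. In particular $k\to\infty$. Set
\[
z=k-\sqrt k\,x,\qquad U_j(x)=\sqrt k\,U(z),\qquad W_j(x)=P(z),\qquad g_j(x)=\sqrt k\,\rho(z),
\]
with $g_j=0$ for $x\ge\sqrt k$. By Stirling's formula and Scheff\'e's lemma, $g_j\to g$ locally uniformly and in $L^1(\R)$. We have
\[
\int U_jg_j=\gamma,\qquad W_j=\frac1{g_j}\int_{-\infty}^x(\gamma-U_j)g_j,
\]
and, for $x<(k-1)/\sqrt k$,
\begin{equation}\label{odej}
\Big(1-\frac x{\sqrt k}\Big)U_j''-\Big(x+\frac{W_j}{\sqrt k}\Big)U_j'+\Big(W_j-1-\frac\gamma{\sqrt k}-\frac{\mu-1}{\sqrt k}U_j\Big)U_j=0.
\end{equation}
The $U_j$ are bounded in $L^1_{\rm loc}$, and $|W_j|\le\gamma/g_j$. Apply Helly's theorem to the monotone functions $\int_{-\infty}^xU_jg_j$. Along a subsequence, $W_j$ then converges pointwise to a locally bounded function $W$. So the coefficients of \eqref{odej}, viewed as a linear equation and divided by $1-x/\sqrt k$, converge in $L^1_{\rm loc}$ to those of $Z''-xZ'+(W-1)Z=0$.

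Let $\lambda_j=U_j(0)+|U_j'(0)|$. Along a further subsequence, $U_j/\lambda_j$ converges in $C^1_{\rm loc}$ to a nontrivial solution $Z\ge0$ of the limit equation. It has no double zeros, so $Z>0$. Since $\int U_jg_j=\gamma$, the $\lambda_j$ are bounded, and we may assume $\lambda_j\to\lambda\ge0$. Fatou's lemma gives $\int\lambda Zg\le\gamma$.

It remains to identify $W$. For $z\ge k$ and large $j$, \eqref{P1} gives $P\le cR(k)\le\gamma/g_j(0)<1$. By \eqref{ode}, $zU''+(k-z+P)U'>0$ there. If $U'\ge0$ at some $z\ge k$, then $U$ would increase from that point on, which contradicts $U\to0$. Hence $U_j\le\lambda_j$ on $(-\infty,0]$. It follows that $Z\le1$ there, and that $\int_{-\infty}^xU_jg_j\to\int_{-\infty}^x\lambda Zg$ for every $x$. Thus $W$ has the form required in Lemma \ref{liouville}, $Z\in C^2(\R)$, and we have a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{profile}]
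For $U\in X_+$, let $c$ and $P$ be given by \eqref{cP}. The operator $L=-\Delta+\frac12(1-P/z)\,y\cdot\nabla+1$ on $\R^n$ has locally bounded coefficients by \eqref{P2}. On radial functions,
\[
Lw=-zw''-(k-z+P)w'+w.
\]
Define $\Phi(U)$ to be the bounded solution $w$ of
\begin{equation}\label{Phi}
Lw+\big((c-P)_++(\mu-1)U\big)w=(P-c)_+U\qquad\text{in }\R^n.
\end{equation}
It is obtained as a limit of solutions of Dirichlet problems in balls. If $A$ is large in terms of $\|P\|_{L^\infty}$ and $k$, then
\[
L(A+z)>0,\qquad L(A+z)^{-\frac12}\ge\tfrac14(A+z)^{-\frac12}.
\]
The first inequality gives the comparison principle for bounded functions. So $w$ is unique, radial and nonnegative, and it is positive unless the right side of \eqref{Phi} vanishes identically. The second inequality and \eqref{P2} give
\begin{equation}\label{wdecay}
\Phi(U)\le C(1+z)^{-\frac12},
\end{equation}
uniformly for $U$ in bounded sets. Together with local $W^{2,q}$ estimates and uniqueness, this shows that $\Phi:X_+\to X_+$ is compact and continuous. Comparison with constants yields
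\begin{equation}\label{Phib}
\|\Phi(U)\|\le C(k)\|U\|^2,\qquad\|\Phi(U)\|\le\frac{\sup P_+}{\mu-1}.
\end{equation}

Fix $\zeta\in X_+$ which is positive on $[0,1)$ and zero on $[1,\infty)$. Suppose that
\[
U=\Phi(U)+t\zeta,\qquad t\ge0,\qquad c[U]\le\gamma/\sqrt k.
\]
Then $t\le c[U]/c[\zeta]$ is bounded. Choose $z_*\in(0,k)$ with $\frac{z_*}{k-z_*}=\frac{\mu-1}2$. By \eqref{P1}, $P\le\frac{\mu-1}2\|U\|+cR(z_*)$ everywhere. So \eqref{Phib} gives $\|U\|\le\frac12\|U\|+C$. Hence $\|U\|<M_0$ for some $M_0$ independent of $U$ and $t$.

If moreover $U\ne0$, then $\Phi(U)>0$. Indeed, otherwise $(P-c)_+U\equiv0$ and $U=t\zeta$ with $t>0$. Then $P(1)=cR(1)>c$, so $(P-c)_+U>0$ slightly to the left of $z=1$, a contradiction. Thus $U$ is a positive solution of \eqref{ode} on $(1,\infty)$, and $c[U]\ne\gamma/\sqrt k$ by Lemma \ref{barrier}.

Lemma \ref{index} therefore applies to $O=\{U\in X_+:\ c[U]<\gamma/\sqrt k,\ \|U\|<M_0\}$. It gives a fixed point $U>0$, which solves \eqref{ode}. Set $V=-\int_0^zP(\xi)\xi^{-1}d\xi$. Then $|\nabla V|=|P|/\sqrt z$, so \eqref{decay} follows from \eqref{P2} and \eqref{wdecay}. The elliptic equations for $U$ and $V$ hold weakly in all of $\R^n$, and both functions are smooth by elliptic regularity.
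\end{proof}

To place this solution in a bounded domain, we need to invert the linearized system after adjusting finitely many parameters in the initial data. For the parabolic-elliptic system, finite-codimensional stability was used to localize self-similar solutions in \cite{CZ,LZ}.

Given $\delta\in(0,\frac14)$ and $T\in(0,1]$, let $m(t)=(|t|/T)^\delta$. With suprema over $t\in[-T,0)$, define
\begin{align*}
\|(\phi,\psi)\|_T&=\sup\frac{|t|\,\|\phi\|_{L^\infty}+|t|^{1/2}\|\nabla\psi\|_{L^\infty}}{m(t)}+\sup\|\psi\|_{L^\infty},\\
\|(F,f)\|_T^*&=\sup\frac{|t|^{3/2}\|F\|_{L^\infty}+|t|^2\|f\|_{L^\infty}}{m(t)}.
\end{align*}

\begin{lemma}\label{linearized}
Let $(\bar u,\bar v)$ be as in Theorem \ref{profile}. There are $\delta\in(0,\frac14)$ and $C,R_0>0$, independent of $T$, with the following property. To each continuous pair $(F,f)$ on $\R^n\times[-T,0)$ with bounded support and $\|(F,f)\|_T^*<\infty$, one can assign linearly a mild solution of
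\begin{equation}\label{lin}
\phi_t-\Delta\phi=-\nabla\cdot(\bar u\nabla\psi+\phi\nabla\bar v+F)-2\mu\bar u\phi-f,\qquad\psi_t-\Delta\psi=\phi,
\end{equation}
such that $\|(\phi,\psi)\|_T\le C\|(F,f)\|_T^*$, and $\phi(-T)$ and $\psi(-T)$ are smooth and supported in $\{|x|\le R_0\sqrt T\}$.
\end{lemma}

\begin{proof}
By scaling we may take $T=1$. Let $\mathcal E$ be the closure of $\mathcal D=\{(\phi,\nabla\psi):\phi,\psi\in C_c^\infty(\R^n)\}$ in the supremum norm. On compact time intervals the coefficients of \eqref{lin} are bounded, so Duhamel's formula makes \eqref{lin} well posed for $(\phi,\nabla\psi)$ in $\mathcal E$. Put
\[
w_j(y)=\big(4^{-j}\phi,\ 2^{-j}\nabla\psi\big)(2^{-j}y,-4^{-j}),\qquad j\ge0.
\]
By self-similarity,
\[
w_{j+1}=Sw_j+h_j,\qquad\|h_j\|\le C4^{-\delta j}\|(F,f)\|_1^*.
\]
Here $S$ is a fixed bounded operator on $\mathcal E$, and $h_j\in\mathcal E$ depends linearly on $(F,f)$.

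Let $S_0$ be the corresponding operator for $\bar u=\bar v=0$. Then $\|S_0^j\|\le C2^{-j}$. On the time interval $[-1,-\frac14]$, the terms $\bar u\nabla\psi$, $\phi\nabla\bar v$ and $\bar u\phi$ of the homogeneous problem are bounded by $C\|w_0\|/(1+|x|)$, by \eqref{decay}. Duhamel's formula therefore shows that $S-S_0$ maps the unit ball to a uniformly H\"older continuous and uniformly decaying family. So $S-S_0$ is compact, and the spectrum of $S$ in $\{|\lambda|>\frac12\}$ consists of isolated eigenvalues of finite algebraic multiplicity.

Choose $\delta\in(0,\frac14)$ such that the circle $|\lambda|=4^{-\delta}$ misses the spectrum. Let $\Pi$ be the spectral projection for the exterior of this circle. It has finite rank. Since $\mathcal D$ is dense, $\Pi$ maps some finite-dimensional subspace $\mathcal D_0\subset\mathcal D$ isomorphically onto $\Pi\mathcal E$. As $S$ is invertible on $\Pi\mathcal E$, we can define $w_0\in\mathcal D_0$ by $\Pi w_0=-\sum_{i\ge0}S^{-i-1}\Pi h_i$. Then
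\[
w_j=S^j(1-\Pi)w_0+\sum_{i<j}S^{j-i-1}(1-\Pi)h_i-\sum_{i\ge j}S^{j-i-1}\Pi h_i,
\]
and the spectral gap gives $\|w_j\|\le C4^{-\delta j}\|(F,f)\|_1^*$. Well-posedness and scaling extend this bound to the intermediate times. Finally, $\|\psi(t)\|_{L^\infty}\le\|\psi(-1)\|_{L^\infty}+\int_{-1}^0\|\phi\|_{L^\infty}\le C\|(F,f)\|_1^*$.
\end{proof}

\section{Proof of main theorems}\label{s-main}
\begin{proof}[Proof of Theorem \ref{thm-bdd}]
Lemma \ref{Lq} with $q>n$ and Lemma \ref{Le}(ii) bound $\|u(t)\|_{L^\infty}+\|v(t)\|_{W^{1,\infty}}$ on $(0,\Tm)$. Lemma \ref{local} then gives $\Tm=\infty$.
\end{proof}

For the blow-up theorem we split the correction into an inner part on $\R^n$ and an outer part on $\Omega$, as in the parabolic gluing method (see \cite{DPW}).

\begin{proof}[Proof of Theorem \ref{thm-blow}]
We take $x_0=0$ and work on the time interval $[-T,0)$. Let $(\bar u,\bar v)$ be given by Theorem \ref{profile}. Fix $\eta\in C_c^\infty(\Omega)$ with $0\le\eta\le1$ and $\eta=1$ on a ball $B$ around $0$.

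Consider continuous pairs $w=(\phi_2,\psi_2)$ on $\bar\Omega\times[-T,0)$ with $\nabla\psi_2$ continuous and $\|w\|_T\le\epsilon\le1$. Let $(\phi_1,\psi_1)$ be given by Lemma \ref{linearized} for
\[
F=\eta(\bar u\nabla\psi_2+\phi_2\nabla\bar v),\qquad f=2\mu\eta\bar u\phi_2.
\]
This pair depends linearly on $w$, and $\|(\phi_1,\psi_1)\|_T\le C\|w\|_T$. The functions $\tilde u=\bar u+\phi_1$ and $\tilde v=\bar v+\psi_1$ satisfy $\tilde u_t-\Delta\tilde u=-\nabla\cdot F_1-\mu f_1$ and $\tilde v_t-\Delta\tilde v=\tilde u$, where
\[
F_1=\bar u\nabla\bar v+\bar u(\nabla\psi_1+\eta\nabla\psi_2)+(\phi_1+\eta\phi_2)\nabla\bar v,\qquad f_1=\bar u^2+2\bar u(\phi_1+\eta\phi_2).
\]
Put
\[
u=\eta\tilde u+\phi_2,\qquad v=\eta\tilde v+\psi_2.
\]
A direct computation shows that $(u,v)$ solves \eqref{KS} and \eqref{bc} if $(\phi,\psi)=(\phi_2,\psi_2)$ solves
\begin{equation}\label{outer}
\phi_t-\Delta\phi=\nabla\cdot F_2+f_2,\qquad\psi_t-\Delta\psi=\phi+g_2,\qquad\frac{\partial\phi}{\partial\nu}+F_2\cdot\nu=\kappa|\phi_2|^p,\qquad\frac{\partial\psi}{\partial\nu}=0,
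\end{equation}
with
\begin{align*}
F_2&=\eta F_1-u\nabla v+2\tilde u\nabla\eta,\\
f_2&=au+\mu(\eta f_1-u^2)-F_1\cdot\nabla\eta-\tilde u\Delta\eta,\\
g_2&=-v+2\nabla\eta\cdot\nabla\tilde v+\tilde v\Delta\eta.
\end{align*}
For given $w$, let $\Psi(w)$ be the mild solution $(\phi,\psi)$ of \eqref{outer} which vanishes at $t=-T$. We show that $\Psi$ is a contraction.

In any smooth bounded domain, the Gaussian bounds for the Neumann heat kernel give
\[
\int_\Omega\big(|\nabla_xG_\sigma|+|\nabla_yG_\sigma|\big)\,dy+\int_{\partial\Omega}G_\sigma\,dS_y\le C\sigma^{-\frac12}\qquad(0<\sigma\le1).
\]
Also, $\int_{-\infty}^t(t-t')^{-1/2}|t'|^{-b}\,dt'=C|t|^{1/2-b}$ for $b=\frac32-\delta$ and for $b=1-\delta$. Hence, with $C$ independent of $T$ and $\epsilon$,
\begin{equation}\label{Psi}
\|\Psi(w)\|_T\le C\|(F_2,f_2)\|_T^*+C\sup\frac{|t|\,\|g_2\|_{L^\infty}+|t|^{3/2}\|\phi_2\|_{L^\infty}^p}{m(t)},
\end{equation}
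and the corresponding estimate holds for differences.

The functions $F_2$, $f_2$ and $g_2$ are sums of terms which are constant, linear or quadratic in $w$. On $B$ the critical constant and linear terms cancel:
\[
F_2=-(\phi_1+\phi_2)\nabla(\psi_1+\psi_2),\qquad f_2=au-\mu(\phi_1+\phi_2)^2,\qquad g_2=-v.
\]
On $\Omega\setminus B$, \eqref{decay} gives $\bar u\le C|t|^{-1/2}$ and $|\nabla\bar v|\le C$. On all of $\Omega$ we have $|\bar v|\le C(1+|\ln|t||)$. So every constant or linear term is smaller than the scale invariant size, which is $|t|^{-3/2}$ for $F_2$, $|t|^{-2}$ for $f_2$ and $|t|^{-1}$ for $g_2$, by at least the factor
\[
C|t|^{\frac12}(1+|\ln|t||)\le C|t|^{\frac14}\le CT^{\frac14}m(t).
\]
The quadratic terms are bilinear expressions bounded uniformly in $T$ in the norms of \eqref{Psi}. Since $1<p<\frac32$, the boundary term has size at most $C\epsilon^p$ and Lipschitz constant at most $C\epsilon^{p-1}$. Altogether,
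\[
\|\Psi(w)\|_T\le C(T^{\frac14}+\epsilon^p),\qquad\|\Psi(w)-\Psi(w')\|_T\le C(T^{\frac14}+\epsilon^{p-1})\|w-w'\|_T.
\]
Choosing first $\epsilon$ and then $T$ small, we obtain a fixed point.

The resulting pair $(u,v)$ is a weak solution with smooth, compactly supported initial data. On compact subintervals of $[-T,0)$, the functions $u$, $v$ and $\nabla v$ are bounded. By parabolic regularity, $(u,v)$ is a classical solution.

We check that it can be taken nonnegative. The function $\phi_1(-T)$ is supported in $\{|x|\le R_0\sqrt T\}$ and is bounded by $C\epsilon/T$. On that ball, $\bar u(-T)\ge T^{-1}\min_{|y|\le R_0}U>0$. So $u(-T)=\eta\tilde u(-T)\ge0$ if $\epsilon$ was chosen small enough, and $u\ge0$ by the maximum principle. Adding $Ae^{-(t+T)}$ to $v$ does not affect the equations, and for large $A$ it makes $v(-T)$, and hence $v$, nonnegative.

Finally,
\[
|t|\,\|u(t)-\bar u(t)\|_{L^\infty(\Omega)}\le C\epsilon\,m(t)+C|t|^{\frac12}\to0\qquad\text{as }t\nearrow0.
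\]
Shifting time by $T$ and undoing the normalization of Section \ref{s-local} completes the proof.
\end{proof}

\end{document}
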